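# Geometry of the Minimal Spanning Forest of the Free Field: A Transition in Dimension 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give each edge of $\mathbb Z^d$, $d\ge3$, the maximum along that edge of the Gaussian free field on the cable graph. We prove that the minimal spanning forest for these weights is a.s. a single tree if $d\le6$, and has infinitely many trees if $d\ge7$. In the second case the trees are six-dimensional. The proof rests on an exact formula: in a finite network, the root of the tree of a vertex is distributed according to harmonic measure.

## 1. Introduction

Suppose that the edges of $\mathbb Z^d$ carry distinct weights. The **minimal spanning forest** (MSF) is what remains after deleting each edge whose endpoints are joined to each other, or are both joined to infinity, by lighter edges. It can also be grown by **invasion**: start from a vertex, and repeatedly add the lightest edge leading to a new vertex. The MSF is the union of all invasion trees. Two vertices lie in the same component exactly when their invasion trees differ by finitely many edges; see Lyons, Peres and Schramm (2006). Write $T(x)$ for the component of $x$.

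For the *uniform* spanning forest, the dependence on dimension is well understood. Pemantle (1991) showed that it is connected iff $d\le4$. Benjamini, Kesten, Peres and Schramm (2004), denoted BKPS below, showed that its trees have stochastic dimension 4, and determined how they touch.

BKPS were motivated in part by the corresponding problem for the MSF with i.i.d. weights, raised by Newman and Stein (1994). Those authors expected a transition at dimension 8, and BKPS conjectured that the trees have stochastic dimension 8. Jackson and Read (2010) argued that both numbers should be 6. The i.i.d. forest is connected in $\mathbb Z^2$ (Chayes, Chayes and Newman (1985); Alexander and Molchanov (1994)) and in slabs (Newman, Tassion and Wu (2017)). The recent preprint arXiv:2612.09960 shows that it is disconnected in high dimensions. To our knowledge, its connectivity has not been proved in $\mathbb Z^d$ for any $d\ge3$.

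We locate the transition for a canonical family of dependent weights. Let $d\ge3$. Take the Gaussian free field on $\mathbb Z^d$, and interpolate it along the edges by independent Brownian bridges. This is the free field $\varphi$ on the **cable graph**. Give the edge $e$ the weight
$$U_e:=\max_e\varphi .$$
The resulting MSF describes how water drains from the landscape $\varphi$.

**Theorem 1.1.** *The MSF of the free field on $\mathbb Z^d$ is a.s. a single tree if $3\le d\le6$, and a.s. has infinitely many trees if $d\ge7$.*

In particular, for $d\le6$ any two invasion trees coincide outside a finite set. Put $\langle xy\rangle:=1+|x-y|$, and let $B(x,r)$ be the ball of radius $r$ about $x$. The relations $\preccurlyeq,\succcurlyeq,\asymp$ hide constants that depend only on $d$, unless stated otherwise.

**Theorem 1.2.** *Let $d\ge7$. Then for all $x,y\in\mathbb Z^d$ and $r\ge1$,*
$$\mathbf P[y\in T(x)]\preccurlyeq\langle xy\rangle^{6-d},\qquad \mathbf E\,|T(0)\cap B(0,r)|\asymp r^6 .$$

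Thus the Jackson–Read predictions for the threshold and for the dimension of the trees hold in this model, and the critical dimension belongs to the connected side. We do not settle the i.i.d. problem, which remains open for $3\le d\le6$.

Our main tool is a property that this forest shares with the uniform spanning forest. Consider a finite connected network with a boundary $\partial$ consisting of leaves. Let $\varphi$ vanish on $\partial$, and let $\partial$ play the role of infinity. Each tree then contains one point of $\partial$, its **root**.

**Theorem 1.3.** *The root of the tree of a vertex $x$ has the law of the point at which random walk from $x$ first hits $\partial$.*

Here is an overview of the proof of connectivity. Water collects in *lakes*, which by a theorem of Lupu and Werner (2018) are distributed like the sign clusters of $\varphi$. Reveal the lakes in order of increasing level. By Theorem 1.3, the conditional probability that $0$ lies in a given tree is a harmonic measure. This bounded martingale jumps whenever a lake is revealed.

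Suppose that there are several trees. We show that the lakes met by a random walk of $n$ steps contribute at least a constant times $\kappa_n^2n^{1-d/2}$ to the quadratic variation, where $\kappa_n^2$ is the typical capacity of the largest of them. For $d\le6$ the sum of these contributions over dyadic $n$ diverges, a contradiction. For $d\le5$ the divergence follows from the one-arm bound of Cai and Ding (2024). Dimension 6, whose special role for sign clusters was explained by Werner (2021), needs a separate argument. It is similar in spirit to the treatment of four-dimensional loop-erased walk in Lawler (1991).

Section 2 collects the free field properties we need. Section 3 describes the lakes and proves Theorem 1.3. Section 4 estimates $\kappa_n$, and Section 5 studies the martingale. The main results are proved in Section 6.

## 2. Relevant free field properties

A **cable network** is a locally finite graph whose edges are intervals of positive length. In $\mathbb Z^d$ all lengths are 1. For a closed set $F$, let $G_F$ be the Green function of the network grounded on $F$, normalized so that $G_F(x,x)$ is the effective resistance from $x$ to $F\cup\{\infty\}$. The **free field off $F$** is the continuous centered Gaussian process with covariance $G_F$. In $\mathbb Z^d$, the function $G:=G_\emptyset$ satisfies $G(x,y)\asymp\langle xy\rangle^{2-d}$.

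Let $X$ be Brownian motion on the cables, independent of the field. Its successive vertices $X_0,X_1,\dots$ form a random walk, and we put $X[0,n]:=\{X_0,\dots,X_n\}$. Let $u_F(x)$ be the probability that $X$, started at $x$, hits $F$.

A compact set $F$ in the cable graph of $\mathbb Z^d$ has an equilibrium measure $\nu_F$, of total mass $\operatorname{Cap}F$. For a finite set $A$ of vertices,
$$\operatorname{Cap}A=2d\sum_{z\in A}\mathbf P_z[X_n\notin A\text{ for all }n\ge1]\succcurlyeq|A|^{1-2/d}.\tag{2.1}$$
If $K$ is connected and contains a vertex, then $\operatorname{Cap}K\asymp\operatorname{Cap}(K\cap\mathbb Z^d)$. For a vertex $w$, put
$$\sigma(F,w):=\bigl(\operatorname{Cap}(F\cup\{w\})-\operatorname{Cap}F\bigr)^{1/2}.$$
This is bounded and decreasing in $F$. For $w\notin F$ it equals $(1-u_F(w))/\sqrt{G_F(w,w)}$.

A **stopping set** is a random closed set $S$, with finitely many components, such that for each open $O$ the event $S\subset O$ is determined by the field on $O$. We use five known facts.

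**(F1) Markov property** (Lupu (2016)). Given a compact stopping set $S$ and the field on it, the field outside $S$ is a free field off $S$ plus the harmonic extension of its boundary values.

**(F2) Loop soup** (Lupu (2016)). Let $\psi$ be the free field off $F$. Then $\psi^2/2$ is distributed as the occupation field of those loops of a Poisson loop soup that avoid $F$. The **sign clusters**, that is, the closures of the components of $\{\psi\ne0\}$, are the closures of the clusters of these loops. In $\mathbb Z^d$ they are bounded. Two points lie in one sign cluster with probability
$$\frac2\pi\arcsin\rho_F(x,y)\le\rho_F(x,y):=\frac{G_F(x,y)}{\sqrt{G_F(x,x)G_F(y,y)}}.$$
Consequently, the fields off different sets can be coupled so that $|\psi|$ decreases as $F$ grows, and events decreasing in $|\psi|$ are positively correlated. The function $\rho_F$ also decreases in $F$, because $\rho_F^2$ is the product of the probabilities of reaching $y$ from $x$, and $x$ from $y$, before $F$.

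**(F3) Shifts.** Let $S$ be a stopping set and $h\in\mathbb R$. On the event that $S$ is compact, replacing $\varphi$ by $\varphi+h$ multiplies the joint law of $S$ and the field on $S$ by
$$\exp\Bigl(h\int\varphi\,d\nu_S-\tfrac12h^2\operatorname{Cap}S\Bigr).$$
This is the Cameron–Martin formula combined with (F1).

**(F4) Lévy's identity** (Lupu and Werner (2018)). Let $\varphi,\psi$ be free fields off the boundary $\partial$ of a finite cable network. Let $I(p)$ be the minimum, over paths from $p$ to $\partial$, of the maximum of $\varphi$ along the path. The **$\delta$-length** of a simple path is the local time of $\psi$ at zero along it, and $\delta(\cdot,\cdot)$ is the resulting pseudo-metric. Then, as pairs of fields,
$$(I-\varphi,\;I)\overset{\rm law}=\bigl(|\psi|,\;\delta(\cdot,\partial)\bigr).$$
Brownian local time is a multiple of the Minkowski content of the zero set (Kingman (1973)). So $\delta$-length is a local function of $|\psi|$, and it decreases as $|\psi|$ increases in the coupling of (F2).

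**(F5) One-arm bound** (Cai and Ding (2024)). For $d=3,4,5$, the sign cluster of $0$ leaves $B(0,r)$ with probability $\preccurlyeq r^{1-d/2}$.

The next lemma is a version of the capacity law in Ding and Wirth (2020) and in Drewitz, Prévost and Rodriguez (2022).

**Lemma 2.1.** *In $\mathbb Z^d$, let $F$ be the union of the sign clusters of finitely many vertices, and let $K$ be the sign cluster of a vertex $w$. Put $\Delta:=\operatorname{Cap}(F\cup K)-\operatorname{Cap}F$ and $\sigma:=\sigma(F,w)$. Then for $h>0$ and $t\ge1$,*
$$1-\mathbf E\bigl[e^{-h^2\Delta/2}\mid F\bigr]\le h\sigma,\qquad\mathbf P[\Delta\ge t\mid F]\asymp\sigma/\sqrt t .$$

*Proof.* We may assume that $w\notin F$. Apply (F3) to $F$ and to $F\cup K$. It shows that $\mathbf E[e^{-h^2\Delta/2}\mid F]$ is the probability that the sign cluster of $w$ for $\varphi+h$ is bounded, given that the clusters of the earlier vertices form $F$.

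Under this conditioning, the value at $w$ is normal with mean $h(1-u_F(w))$ and variance $G_F(w,w)$. Bounded clusters have symmetric signs, by (F3), and unbounded ones are positive. So the cluster is unbounded with probability equal to the expected sign at $w$. This is $\mathbf P[|\xi|\le h\sigma]\le h\sigma$, where $\xi$ is standard normal.

The transform $\mathbf P[|\xi|>h\sigma]$ is also that of the first zero of a Brownian motion after time $\sigma^2$. Hence $\mathbf P[\Delta>t\mid F]=\frac2\pi\arcsin(\sigma/\sqrt t)$ for $t\ge\sigma^2$. ∎

## 3. Lakes and harmonic measure

In $\mathbb Z^d$, the **level** $I(p)$ of a point is the infimum, over paths from $p$ to infinity, of the supremum of $\varphi$ along the path. It is continuous, and positive by (F2). The set
$$C_a:=\{I\le a\}$$
is the union of the unbounded components of $\{\varphi\le a\}$. Let $\mathcal F_a$ be generated by $C_a$ and the field on it.

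A **lake** is the closure of a component of $\{\varphi<I\}$. On a lake $K$ the level has a constant value $\ell(K)$. Each vertex $x$ is a.s. an interior point of a lake $K(x)$. We use the same terms in a finite network, with $\partial$ in place of infinity and $C_0=\partial$.

**Lemma 3.1.** *For $a>0$, invasion from any vertex of $\mathbb Z^d$ a.s. reaches $C_a$ in finitely many steps.*

*Proof.* The first invaded vertices $v_0,\dots,v_j$ can be found by an exploration. At each step, raise a water level. Follow every cable leading to a new vertex up to the first point where $\varphi$ reaches that level, until one of these cables has been crossed.

Let $S$ be the explored set together with the components of $\{\varphi\le a\}$ that contain some $v_i$. This is a stopping set. On each partly explored cable, $\varphi$ is largest at the end of the explored segment. Hence $\varphi\ge a$ on the boundary of $S$.

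If no $v_i$ is in $C_a$, then $S$ is compact and $\int\varphi\,d\nu_S\ge a\operatorname{Cap}S$. By (F3) with $h=a$ and by (2.1), this has probability at most $\exp(-ca^2j^{1/3})$. ∎

The forest can now be described in terms of lakes. The following statements hold a.s.

Lakes are bounded, by Lemma 3.1. Each lake has a boundary point that is a local maximum of $\varphi$, since otherwise every path out of it would rise above its level. Distinct local maxima have distinct values. Two lakes cannot share such a point, for then every path out of their union would rise above their common level. Thus **distinct lakes have distinct levels**.

Suppose that the lake $K$ contains a vertex. The lightest edge leaving its vertex set has weight $\ell(K)$ and leads to a lower lake. Call this edge the **outlet** of $K$. The MSF contains the outlets and connects the vertices within each lake. Every other edge between two lakes is heavier than both levels, and is deleted.

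Following outlets from $K(x)$ gives the **chain** of $x$, which is also the sequence of lakes filled by the invasion from $x$. Two vertices lie in the same tree iff their chains meet. A path along which $I$ is non-increasing can leave a lake only through its outlet, so it follows the chain.

For $x\notin C_a$, let $z_a(x)$ be the vertex at which the chain of $x$ enters $C_a$. For $x\in C_a$, let $z_a(x):=x$. Then $z_a\circ z_b=z_a$ for $a\le b$. If $\ell(K)>a$, then $z_a$ has a constant value $z_a(K)$ on the vertices of $K$. The chains that start in $C_a$ are $\mathcal F_a$-measurable.

*Proof of Theorem 1.3.* By (F4), we may suppose that $|\psi|=I-\varphi$ and $\delta(\cdot,\partial)=I$. The level is non-increasing along a $\delta$-geodesic from $x$ to $\partial$. So every such geodesic ends at the root of $x$.

Partition $\partial$ into nonempty sets $\partial_1$ and $\partial_2$. Put $\delta_i:=\delta(x,\partial_i)$, and let $h_i$ be the probability that the walk from $x$ first hits $\partial$ in $\partial_i$. It suffices to prove $\mathbf P[\delta_1<\delta_2]\ge h_1$, since the same bound with the indices exchanged then forces equality.

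For $\eta\ge0$, let $Z_\eta:=\min(\delta_1+\eta,\delta_2)$. By bounded convergence,
$$\eta^{-1}\,\mathbf E[Z_\eta-Z_0]\to\mathbf P[\delta_1<\delta_2]\qquad(\eta\downarrow0).\tag{3.1}$$
Also $\mathbf EZ_0=\mathbf EI(x)=\mathbf E|\psi_x|$, because $\varphi_x$ is centered.

The set $S:=\{p:\delta(p,\partial_2)\le\eta\}$ is a stopping set for $\psi$, and $\psi$ vanishes on its boundary. If $x\notin S$, then $Z_\eta=\eta+\delta(x,\partial_1\cup S)$. By (F1), and (F4) applied off $\partial_1\cup S$, the last distance has the same conditional mean as $|\psi_x|$. Therefore
$$\mathbf E[Z_\eta-Z_0]\ge\eta\,\mathbf P[x\notin S]-\mathbf E\bigl[|\psi_x|;\,x\in S\bigr].\tag{3.2}$$

Let $S'$ be the union of the components of $\{\varphi\le\eta\}$ that meet $\partial_2$. If $x\in S$, then $\varphi\le I\le\eta$ along a geodesic from $x$ to $\partial_2$. So $x\in S'$ and $|\psi_x|\le\eta-\varphi_x$.

Let $h$ be the probability, given $S'$, that $X$ started at $x$ hits $S'$ no later than $\partial_1$. Applying (F1) at $S'$ gives
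$$0=\mathbf E\varphi_x=\mathbf E[\varphi_x;\,x\in S']+\eta\,\mathbf E[h;\,x\notin S'].$$
Hence
$$\mathbf E\bigl[|\psi_x|;\,x\in S\bigr]\le\mathbf E[\eta-\varphi_x;\,x\in S']=\eta\,\mathbf Eh .$$
As $\eta\downarrow0$, the set $S'$ decreases to $\partial_2$. Thus $\mathbf Eh\to h_2$ and $\mathbf P[x\in S]\to0$. Now (3.1) and (3.2) give $\mathbf P[\delta_1<\delta_2]\ge1-h_2=h_1$. ∎

Start $X$ at a vertex $x$. If $x\in C_a$, put $Y_a:=x$. Otherwise, $X$ first meets $C_a$ inside a cable that has exactly one endpoint in $C_a$, and we let $Y_a$ be that endpoint.

**Proposition 3.2.** *Fix $a>0$, and condition on $\mathcal F_a$ in $\mathbb Z^d$.*

1. *Outside $C_a$, the field $\varphi-a$ is a free field off $C_a$.*
2. *Outside $C_a$, the depth $I-\varphi$ is distributed as $|\psi|$, for a free field $\psi$ off $C_a$. For a vertex $x\notin C_a$, the least $\delta$-length of a path from $x$ to $C_a$ is $I(x)-a$. It is attained by a path that follows the chain of $x$.*
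3. *The vertex $z_a(x)$ has the same law as $Y_a$ for $X$ started at $x$.*

*Proof.* Let $S_N$ consist of the complement of $(-N,N)^d$ and the components of $\{\varphi\le a\}$ that meet this complement. These sets decrease to $C_a$. By (F1), outside $S_N$ the field is a free field plus a harmonic function. Its boundary values equal $a$, except on the boundary of the box.

The walk a.s. hits the nonempty stationary ergodic set $C_a$. By Cauchy–Schwarz, the exceptional boundary values therefore contribute $o(1)$ in $L^1$ at each fixed point. Letting $N\to\infty$ proves the first assertion.

Now apply (F4) and Theorem 1.3 to the free field on the finite network $(-N,N)^d\setminus C_a$. On each bounded set, this field converges in total variation to $\varphi-a$. The chain from a vertex to $C_a$ is finite, and is determined by the field on the cables that touch its lakes. So the levels, geodesics and entry points associated with finitely many vertices are determined by the field on a bounded set. The remaining assertions follow in the limit. ∎

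For a finite set $W$ of vertices, put $I(W):=\min_WI$ and $F(W):=\bigcup_{w\in W}K(w)$.

**Corollary 3.3.** *The lakes of the vertices of $\mathbb Z^d$ have the same joint law as their sign clusters, and*
$$\mathbf P[I(W)>a\mid F(W)]=\exp\bigl(-\tfrac12a^2\operatorname{Cap}F(W)\bigr).\tag{3.3}$$

*Proof.* The event $I(W)>a$ says that all sign clusters of $\varphi-a$ meeting $W$ are bounded. On this event, by Proposition 3.2, their union has the same law as $F(W)$. By (F3), this restricted law is the law for $\varphi$ weighted by $\exp(-\frac12a^2\operatorname{Cap})$. Letting $a\downarrow0$ gives the first assertion, and (3.3) follows. ∎

## 4. Lakes along a random walk

For a finite set $W$ of vertices, define
$$\kappa(W):=\sup_{a>0}\frac{\mathbf P[I(W)\le a]}a .$$
This function is increasing, subadditive and translation invariant.

A lake is **$t$-large** if it contains a vertex and has capacity at least $t$. Let $q_t(W)$ be the probability that some $t$-large lake meets $W$, and let $N_t(W)$ be the expected number that do.

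**Lemma 4.1.** *Let $W=\{w_1,\dots,w_m\}$ and $F_i:=F(\{w_1,\dots,w_i\})$. For $t\ge1$,*
$$\kappa(W)\asymp\sum_{i=1}^m\mathbf E\,\sigma(F_{i-1},w_i),\tag{4.1}$$
$$q_t(W)\le\frac{3\kappa(W)}{\sqrt t},\qquad\frac{\kappa(W)}{\sqrt t}\preccurlyeq N_t(W)\le\frac{q_t(W)}{1-q_t(W)}.\tag{4.2}$$
*The last expression also bounds the expected number of $t$-large sign clusters meeting $W$ for the free field off any closed set.*

*Proof.* Call the sum in (4.1) $s$, and put $\Delta_i:=\operatorname{Cap}F_i-\operatorname{Cap}F_{i-1}$. By (3.3) and Lemma 2.1,
$$\mathbf P[I(W)\le a]\le\sum_i\mathbf E\bigl[1-e^{-a^2\Delta_i/2}\bigr]\le as .$$
So $\kappa(W)\le s$. Taking $a=t^{-1/2}$ in (3.3) gives $(1-e^{-1/2})q_t\le\kappa(W)/\sqrt t$, the first bound in (4.2).

If $\Delta_i\ge t$, then $K(w_i)$ is a new $t$-large lake. Hence $N_t\succcurlyeq s/\sqrt t$, by Lemma 2.1.

Reveal the clusters of $w_1,w_2,\dots$ in turn. Each time a $t$-large one is found, (F1) and (F2) bound the conditional probability of finding another by $q_t$. Thus $N_t\le\sum_{j\ge1}q_t^j$, also for the field off a closed set.

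Finally, $\kappa(W)\ge\frac13\sqrt t\,q_t\ge\frac13\sqrt t\,N_t/(1+N_t)$. Letting $t\to\infty$ gives $\kappa(W)\succcurlyeq s$. ∎

Put
$$\kappa_n:=\mathbf E\,\kappa(X[0,n]),\qquad\lambda(t):=\mathbf E\biggl[\frac{\mathbf 1\{\operatorname{Cap}K(0)\ge t\}}{|K(0)\cap\mathbb Z^d|}\biggr].$$
Thus $\lambda(t)$ is the mean number of $t$-large lakes per vertex. We have $\kappa_n\le\kappa_{2n}\le2\kappa_n$. Also $\kappa_n\to\infty$, since the walk hits every $C_a$.

**Lemma 4.2.** *For $n\ge1$, $\mathbf P[\kappa(X[0,n])\ge\kappa_n/2]\ge1/216$. If $t\ge1$ and $\sqrt t\ge18\kappa_n$, then*
$$\lambda(t)\preccurlyeq\frac1{nt}.\tag{4.3}$$

*Proof.* Cut the walk into consecutive pieces, ending each as soon as its $\kappa$ exceeds $2\kappa_n$. Every piece has $\kappa\le2\kappa_n+\kappa_0\le3\kappa_n$. Given the past, a piece ends within $n$ steps with probability at most $1/2$. So the number $J$ of pieces needed to cover $X[0,n]$ satisfies $\mathbf P[J>j]\le2^{-j}$. It follows that $\mathbf E\,\kappa(X[0,n])^2\le54\kappa_n^2$, and the Paley–Zygmund inequality gives the first assertion.

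By (4.2), each piece has $q_t\le1/2$ and $N_t\le1$. Hence $\mathbf EN_t(X[0,n])\le\mathbf EJ\le2$. On the other hand, count the times $i\le n$ at which the walk visits a $t$-large lake for the last time. By stationarity and (2.1),
$$\mathbf EN_t(X[0,n])\ge n\,\mathbf E\biggl[\frac{\operatorname{Cap}(K(0)\cap\mathbb Z^d)}{2d\,|K(0)\cap\mathbb Z^d|};\ \operatorname{Cap}K(0)\ge t\biggr]\succcurlyeq nt\,\lambda(t).\qquad∎$$

The dimension enters through the following proposition.

**Proposition 4.3.** *Let $g(n):=\kappa_n^2\,n^{1-d/2}$. If $d\le6$, then $\sum_kg(2^k)=\infty$. If $d\ge7$, then $\kappa_n\asymp n$.*

*Proof for $d\le5$.* By Lemma 2.1, $\mathbf P[\operatorname{Cap}K(0)\ge t]\succcurlyeq t^{-1/2}$. By (F5) and (F2),
$$\mathbf P\bigl[|K(0)\cap\mathbb Z^d|\ge V\bigr]\preccurlyeq r^{1-d/2}+r^2/V .$$
Choose $r=Ct^{1/(d-2)}$ and $V=Cr^2\sqrt t$, with $C$ so large that the second probability is at most half of the first. Then
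$$\lambda(t)\succcurlyeq t^{-1/2}/V\asymp t^{-1-2/(d-2)}.$$
Compare this with (4.3) at $t=\max\{1,(18\kappa_n)^2\}$. We obtain $\kappa_n^2\succcurlyeq n^{d/2-1}$, that is, $g(n)\succcurlyeq1$.

*Proof for $d\ge6$.* Start $X$ at $0$, and put
$$s_n:=\mathbf E\,\sigma\bigl(F(\{X_1,\dots,X_n\}),0\bigr).$$
This sequence is non-increasing. By (4.1) and time reversal, $\kappa_n\succcurlyeq ns_n$. Also $\kappa_n\preccurlyeq n$. So it suffices to prove that $\inf_ns_n>0$ for $d\ge7$, and that $\sum_ks_{2^k}^2=\infty$ for $d=6$. By Corollary 3.3 we may work with the loop soup.

Let $X'$ be an independent copy of $X$, started at $0$ or at a neighbor of $0$. Let $\Sigma$ be the largest, over these starting points, of the expected number of clusters that contain vertices of both walks.

*Step 1: if $\Sigma<\infty$, then $\inf_ns_n>0$.* Let $Z$ be an independent Brownian motion from $0$. The formula for $\sigma$ shows that $s_n$ is at least a constant times the probability that $Z$ avoids the clusters of all $X_i$, $i\ge1$.

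A cluster that contains a vertex and is hit by $Z$ has a vertex within distance 1 of the walk of $Z$. So $Z$ a.s. hits only finitely many of the clusters of the $X_i$. Each of these is bounded.

With positive probability, $Z$ visits none of the vertices $X_i$, $i\ge1$. Condition on two such paths. For large $m$, the clusters of all $X_i$ with $i>m$ avoid $Z$ with positive probability. The same is true of the clusters of $X_1,\dots,X_m$, since these points are at positive distance from the range of $Z$. Both events are decreasing, so their intersection has positive probability.

*Step 2: a bound on $\Sigma$.* Classify the common clusters by the times $i,j$ at which the two walks first visit them. Condition on the walks and on the union $F_{ij}$ of the clusters of $X_0,\dots,X_{i-1},X'_0,\dots,X'_{j-1}$. By (F1) and (F2), the expected number of common clusters is at most
$$\sum_{i,j\ge0}\mathbf E\,\rho_{F_{ij}}(X_i,X'_j),\tag{4.4}$$
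where $\rho_F(x,y):=0$ if $x$ or $y$ is in $F$. Each term is at most
$$\mathbf E\rho_\emptyset(X_i,X_j')\preccurlyeq(1+i+j)^{1-d/2}.$$
The sum converges for $d\ge7$, which settles that case.

*Step 3: the case $d=6$.* Consider the terms of (4.4) with $2^k\le i+j<2^{k+1}$, for large $k$. Put $m:=\lfloor2^{k/20}\rfloor$ and $r:=2^{7k/20}$. The terms with $\min(i,j)<m$ contribute $\preccurlyeq m2^{-k}$.

For the other terms, put $x:=X_i$, $y:=X'_j$ and $D:=|X_{i-m}-X'_{j-m}|$. The events $D\le20r$ contribute in total $\preccurlyeq4^k\cdot r^2\cdot2^{-3k}=2^{-3k/10}$.

Suppose now that $D>20r$. Let $F_x$ be the union of the clusters of $X_{i-m},\dots,X_{i-1}$ formed using only loops contained in $B(x,r)$. Define $F_y$ similarly. Then $F_x\cup F_y\subset F_{ij}$, and
$$\rho_{F_x\cup F_y}(x,y)\preccurlyeq\sigma(F_x,x)\,\sigma(F_y,y)\,D^{-4}.\tag{4.5}$$
To see this, stop the walks from $x$ and $y$ when they leave $B(x,2r)$ and $B(y,2r)$. By symmetry of the Green function, $G_{F_x\cup F_y}(x,y)$ is at most $CD^{-4}$ times the product of the probabilities of leaving these balls before hitting $F_x$ and $F_y$.

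After leaving $B(x,2r)$, the walk avoids $B(x,r)$ with probability bounded below. So the first of these probabilities is $\preccurlyeq1-u_{F_x}(x)$. For the same reason, $G_{F_x\cup F_y}(x,x)\succcurlyeq G_{F_x}(x,x)$. The same estimates hold at $y$, and (4.5) follows.

Given $X_{i-m}$ and $X'_{j-m}$, the two factors $\sigma$ in (4.5) are independent. Indeed, they involve independent increments and loops in disjoint balls.

The set $F_x$ equals the union of the true clusters unless one of these $m$ clusters leaves $B(x,r)$. By (2.1) such a cluster has capacity $\succcurlyeq r^{2/3}$. By Lemma 2.1, this exception has probability $\preccurlyeq mr^{-1/3}\le2^{-k/15}$. So each factor has conditional mean at most $s_m+C2^{-k/15}$.

The sum of $\mathbf E[D^{-4};\,D>20r]$ over our pairs $(i,j)$ is bounded. Altogether,
$$\Sigma\preccurlyeq1+\sum_ks^2_{\lfloor2^{k/20}\rfloor}\preccurlyeq1+\sum_ks_{2^k}^2,$$
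where the last step uses monotonicity. If the right side were finite, Step 1 would give $\inf_ns_n>0$, which makes it infinite. Hence it is infinite. ∎

## 5. A martingale

From now on, $\mathbf P_x$ denotes the law of $X$ started at $x$, with $\varphi$ held fixed.

The hitting time of $C_a$ is monotone in $a$, and $I$ is continuous. Hence $a\mapsto Y_a$ is right-continuous and has left limits $Y_{a-}$.

Fix a level $a$, and suppose that $X$ first meets $C_a$ at a point that is not in a lake of level $a$. Beyond that point on its cable, the level is less than $a$. Brownian motion goes there at once, so $Y_{a-}=Y_a$. Thus
$$\text{a.s., } Y_{a-}\ne Y_a\text{ only if }X\text{ first meets }C_a\text{ in a lake of level }a.\tag{5.1}$$

For a tree $T$, put
$$H_a(x,T):=\mathbf P_x[Y_a\in T],\qquad Q_a(x):=\sum_TH_a(x,T)^2 .$$
Every tree meets $C_{a_0}$, for any fixed $a_0>0$. So the trees can be enumerated by their traces on $C_{a_0}$ in an $\mathcal F_{a_0}$-measurable way. With this enumeration, Proposition 3.2 says that
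$$H_a(x,T)=\mathbf P[x\in T\mid\mathcal F_a]\qquad(a\ge a_0).$$
In particular, $H_a(x,\cdot)$ is a right-continuous martingale with values in $\ell^2$.

Let $K$ be a lake that contains a vertex, with level $\ell$ and tree $T(K)$. By (5.1), the jump of $H(x,T(K))$ at $\ell$ equals
$$v_K(x):=\mathbf P_x\bigl[Y_\ell\in K,\ Y_{\ell-}\notin T(K)\bigr].$$

**Lemma 5.1.** *For every finite $\Lambda\subset\mathbb Z^d$,*
$$\mathbf E\sum_K\Bigl(\sum_{x\in\Lambda}v_K(x)\Bigr)^2\le\mathbf E\sum_T|T\cap\Lambda|^2.\tag{5.2}$$
*As $a\downarrow0$, $Q_a(x)$ converges a.s. to a constant $Q_0$. If $Q_0=1$, the MSF is a.s. connected.*

*Proof.* The martingale $\sum_{x\in\Lambda}H_a(x,\cdot)$ has terminal value $(|T\cap\Lambda|)_T$. Apply orthogonality of increments along finer and finer partitions of $[a_0,\infty)$. Distinct lakes have distinct levels, so Fatou's lemma gives (5.2) on letting $a_0\downarrow0$.

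The process $Q_a(x)$ is a bounded right-continuous submartingale, so it converges a.s. as $a\downarrow0$. The set $C_a$ eventually avoids any fixed ball. The exit laws of a large ball from two fixed points are close in total variation. Hence
$$\sum_T|H_a(x,T)-H_a(y,T)|\to0.\tag{5.3}$$
The limit of $Q_a(x)$ is therefore independent of $x$, and is constant by ergodicity.

If $Q_0=1$, let $T_a$ maximize $H_a(x,\cdot)$. Then $H_a(x,T_a)\to1$, and $H_a(y,T_a)\to1$ by (5.3). So $\mathbf P[y\in T(x)\mid\mathcal F_a]\to1$. ∎

The next proposition shows that if $Q_0<1$, then large lakes produce jumps at every scale where $\kappa_n$ grows.

**Proposition 5.2.** *There are constants $A\ge18$, $\theta\in(0,1)$ and $M\ge1/\theta$, depending only on $d$, with the following property. Given $n$, put*
$$t:=(A\kappa_n)^2,\qquad b:=t^{-1/2},\qquad a:=\theta b,$$
*and let $\mathcal K_n$ be the set of $t$-large lakes with level in $(a,b]$. Suppose that $Q_0<1$, and fix an integer $m\ge2$. Then there are $c,L>0$ such that*
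$$\mathbf E\sum_{K\in\mathcal K_n}v_K(0)\,\mathbf 1\{|z_a(K)|\le L\sqrt n\}\ge c\tag{5.4}$$
*for all sufficiently large $n$ with $\kappa_{mn}\ge M\kappa_n$.*

*Proof.* Start $X$ at $0$ and put $W:=X[0,n]$. Let $W^+$ consist of $W$ and its neighbors, so that $\kappa(W^+)\le(2d+1)\kappa(W)$.

*Step 1: the walk meets a dominant lake.* Let $\mathcal E$ be the event that

- $I(W^+)>a$ and $I(W)\le b$, and
- some $t$-large lake $K$ that meets $W$ lies on the chain of every vertex of $W^+$ of level at most $b$.

On $\mathcal E$, the lake $K$ is the lowest one meeting $W^+$, and $K\in\mathcal K_n$.

By Lemma 4.2 and Markov's inequality, we can fix $A$ so large that $t\ge1$ and that, with probability at least $1/300$,
$$\frac{\kappa_n}2\le\kappa(W)\le\frac{A\kappa_n}{10(2d+1)}.$$
Condition on such a $W$, and write $q:=q_t(W)$. Then $b\kappa(W^+)\le0.1$, and (4.2) gives $1/A\preccurlyeq q\le1/2$.

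By (3.3), with probability at least $(1-e^{-1/2})q\ge0.39q$, some $t$-large lake meets $W$ and $I(W)\le b$. From this event we remove two others. The first is $I(W^+)\le a$, which has probability at most $a\kappa(W^+)\le0.1\theta$.

The second is that $I(W^+)>a$, and some $t$-large lake $K$ meeting $W$ is missed by the chain of a vertex of $W^+$ of level at most $b$. Condition on $\mathcal F_a$, and write the depth as $|\psi|$ using Proposition 3.2. On the event in question, there is a path from $W^+$ to $C_a$ that avoids $K$ and has $\delta$-length at most $b-a$.

Given that $K$ is the sign cluster of a specified vertex of $W$, the field $\psi$ outside it is a free field off $C_a\cup K$. By (F2) and (F4), the $\delta$-lengths for this field dominate those for a free field off $C_a$. So the path exists with conditional probability at most $\mathbf P[I(W^+)\le b\mid\mathcal F_a]$.

Sum over the first vertex of $W$ in $K$, and use the last assertion of Lemma 4.1. The second event has probability at most
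$$\frac q{1-q}\,\mathbf P[I(W^+)\le b]\le2q\cdot b\kappa(W^+)\le0.2q .$$
Thus $\mathbf P[\mathcal E\mid W]\ge0.19q-0.1\theta$. Choosing $\theta$ small gives $\mathbf P[\mathcal E]\ge3\varepsilon$, for some $\varepsilon>0$ depending only on $d$.

Let $\zeta$ be the time of the $n$th step of $X$, and let $\ell:=\ell(K)$. Before time $\zeta$, the motion uses only cables with both endpoints in $W^+$. Hence on $\mathcal E$,
$$X\text{ avoids }\{I<\ell\}\text{ up to time }\zeta,\qquad Y_\ell\in K,\qquad z_a(Y_b)=z_a(K).\tag{5.5}$$

*Step 2: the lake drains nearby.* Apply Proposition 3.2 at levels $b$ and $a$. It shows that $z_a(Y_b)$ has the law of $z_a(z_b(0))=z_a(0)$, which is the law of $Y_a$.

For a finite set $W'$ and $u\ge1$, (3.3) and (4.2) give
$$\mathbf P[I(W')>a]\le1-q_u(W')+e^{-a^2u/2}\le\frac{C\sqrt u}{\kappa(W')}+e^{-a^2u/2}.$$
Take $u$ to be a large multiple of $a^{-2}\asymp\kappa_n^2$. Then choose $M\ge1/\theta$ so that the right side is at most $\varepsilon/2$ whenever $\kappa(W')\ge M\kappa_n/2$.

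Apply Lemma 4.2 to $j$ consecutive stretches of $mn$ steps. Since $\kappa_{mn}\ge M\kappa_n$, the set $W'=X[0,jmn]$ meets the condition on $\kappa(W')$ with probability at least $1-(215/216)^j$. Fix $j$ so that this is at least $1-\varepsilon/4$.

If $I(W')\le a$, then $Y_a$ is within distance 1 of $W'$. For large $L$, therefore,
$$\mathbf P\bigl[|z_a(Y_b)|>L\sqrt n\bigr]\le\varepsilon.\tag{5.6}$$

*Step 3: the walk changes tree.* Fix $Q'\in(Q_0,1)$. Since $b\to0$ as $n\to\infty$, Lemma 5.1 and stationarity show that for large $n$,
$$\mathbf P\bigl[Q_{a'}(X_n)\le Q'\text{ for all }a'\le b\bigr]\ge1-\varepsilon.$$
By (5.5) and (5.6), with probability at least $\varepsilon$ this event and $\mathcal E$ both occur and $|z_a(K)|\le L\sqrt n$.

This intersection is determined by $\varphi$ and by $X$ up to time $\zeta$. On it, by (5.5) and the Markov property at $\zeta$, the conditional probability that $Y_{\ell-}\in T(K)$ equals
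$$\lim_{a'\uparrow\ell}H_{a'}(X_n,T(K))\le\sqrt{Q'}.$$
This proves (5.4) with $c=\varepsilon(1-\sqrt{Q'})$. ∎

We will combine (5.4) with a count of the lakes involved. The point $z_a(K)$ is a translation-equivariant function of $K$ and the field. By mass transport and (4.3), for $r\ge1$,
$$\mathbf E\,\#\{K\in\mathcal K_n:|z_a(K)|\le r\}\preccurlyeq r^d\lambda(t)\preccurlyeq\frac{r^d}{n\kappa_n^2}.\tag{5.7}$$

## 6. Proofs of main results

*Proof of Theorem 1.1.* Let $d\le6$. By Lemma 5.1 it suffices to rule out $Q_0<1$, so suppose that $Q_0<1$.

Fix a power $m$ of 2 with $m^{d/2-1}\ge2M^2$, and put $g_k:=g(m^k)$. Since $g(2n)\le4g(n)$, Proposition 4.3 gives $\sum_kg_k=\infty$.

Call $k$ **good** if $g_{k+1}\ge g_k/2$. For every $k$,
$$g_{k+1}\le\tfrac12g_k+m^2g_k\,\mathbf 1\{k\text{ is good}\}.$$
Summing this over an initial interval of $k$'s shows that $\sum_{k\text{ good}}g_k=\infty$.

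If $k$ is good and $n=m^k$, then $\kappa_{mn}\ge M\kappa_n$. So Proposition 5.2 applies for all large good $k$. Cauchy–Schwarz, (5.4) and (5.7) give
$$\mathbf E\sum_{K\in\mathcal K_n}v_K(0)^2\ \ge\ \frac{c^2}{\mathbf E\,\#\{K\in\mathcal K_n:|z_a(K)|\le L\sqrt n\}}\ \ge\ c'\,\frac{n\kappa_n^2}{n^{d/2}}=c'g_k,$$
where $c'>0$ does not depend on $k$.

Because $M\ge1/\theta$, the level intervals $(a,b]$ for distinct good $k$ are disjoint. Summing over these $k$ gives $\mathbf E\sum_Kv_K(0)^2=\infty$. This contradicts (5.2) with $\Lambda=\{0\}$.

For $d\ge7$, Proposition 6.1 below shows that any fixed number of vertices, placed far enough apart, lie in distinct trees with probability close to 1. Hence there are a.s. infinitely many trees. ∎

**Proposition 6.1.** *If $d\ge7$, then $\mathbf P[y\in T(x)]\preccurlyeq\langle xy\rangle^{6-d}$.*

*Proof.* Consider the free field on a large box, with each outgoing cable ending at its own boundary point. Each edge of the MSF is the lightest edge leaving some finite set. So the event $y\in T(x)$ is witnessed by finitely many weights. By convergence in total variation on bounded sets, it suffices to bound, uniformly in the box, the probability that $x$ and $y$ have the same root.

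For $s\in\partial$, let $H_a(x,s)$ be the $\mathbf P_x$-probability that $Y_a$ has root $s$. By (F1) and Theorem 1.3 this is a martingale. Its terminal value is the indicator that $x$ has root $s$. For any partition of $[0,\infty)$ into intervals of equal length, the probability of a common root therefore equals
$$\sum_sH_0(x,s)H_0(y,s)+\mathbf E\sum_{\text{intervals}}\sum_s\Delta H(x,s)\,\Delta H(y,s),\tag{6.1}$$
where $\Delta$ denotes the increment over an interval.

The first term is at most the probability that independent walks from $x$ and $y$ intersect. This is $\preccurlyeq\langle xy\rangle^{4-d}$.

For fixed $\varphi$, the double sum is at most twice the expected number of intervals in which $Y_a$ changes for both of two independent motions, started at $x$ and $y$. The lakes of the finitely many interior vertices contain balls of some radius $\eta>0$ about them. Each change of $Y_a$ requires a new trip of $X$ from a vertex to distance $\eta$. So the number of changes has finite $\mathbf P_x$-expectation.

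By dominated convergence, as the mesh tends to zero, the upper limit of the double sum is at most
$$2\sum_aw_a(x)w_a(y),\qquad w_a(x):=\mathbf P_x[Y_{a-}\ne Y_a].$$
The double sums are uniformly integrable, by Burkholder's inequality for bounded martingales. By (5.1), only levels of lakes contribute. There are two kinds of lakes.

If the lake $K$ contains a vertex, then
$$w_{\ell(K)}(x)\le u_K(x)\preccurlyeq\sum_{z\in K\cap\mathbb Z^d}G(x,z).$$
By (F4) and (F2), these lakes contribute in expectation
$$\preccurlyeq\sum_{z,z'}G(x,z)\,G(z,z')\,G(z',y)\preccurlyeq\langle xy\rangle^{6-d}.$$

Any other lake is an interval $[\alpha,\beta]$ inside a cable. Measure distance from the endpoint $z$ on its higher side, so that the lake drains at $\beta$. For $Y_a$ to change at its level, $X$ must reach $\alpha$ from $z$ and then return to $z$ before reaching $\beta$. Hence
$$w_{\ell(K)}(x)\preccurlyeq G(x,z)\,\frac{\beta-\alpha}\beta .$$

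For a given cable and endpoint $z$, these intervals have disjoint interiors. They lie beyond the first zero $\alpha_0$ of the depth, measured from $z$; put $\alpha_0:=1$ if there is none. So
$$\sum\Bigl(\frac{\beta-\alpha}\beta\Bigr)^2\le\int_{\alpha_0}^1\frac{dr}r=\log\frac1{\alpha_0}.$$
The depth is distributed as $|\psi|$. The variable $\psi_z$ has bounded density, and the oscillation of $\psi$ on a segment of length $r$ is of order $\sqrt r$. Thus $\mathbf P[\alpha_0<r]\preccurlyeq\sqrt r$, and $\mathbf E\log(1/\alpha_0)\preccurlyeq1$. These lakes therefore contribute
$$\preccurlyeq\sum_zG(x,z)G(y,z)\preccurlyeq\langle xy\rangle^{4-d}.$$
Inserting the three estimates in (6.1) completes the proof. ∎

*Proof of Theorem 1.2.* Both upper bounds follow from Proposition 6.1.

For the lower bound, note that $Q_0<1$, since the forest is disconnected. By Proposition 4.3, $\kappa_n\asymp n$. So Proposition 5.2 applies to all large $n$, for a suitable fixed $m$.

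Let $\Lambda:=B(0,L\sqrt n)\cap\mathbb Z^d$. Translate (5.4) to each $x\in\Lambda$ and sum:
$$\mathbf E\sum_{K\in\mathcal K_n}\mathbf 1\{|z_a(K)|\le2L\sqrt n\}\sum_{x\in\Lambda}v_K(x)\succcurlyeq|\Lambda|.$$
By (5.7), the expected number of lakes in this sum is $\preccurlyeq|\Lambda|/n^3$. Cauchy–Schwarz and (5.2) now give
$$|\Lambda|\,n^3\preccurlyeq\mathbf E\sum_T|T\cap\Lambda|^2\le|\Lambda|\;\mathbf E\,|T(0)\cap B(0,2L\sqrt n)|.$$
Hence $\mathbf E|T(0)\cap B(0,r)|\succcurlyeq r^6$. ∎

## 7. Further remarks

**Remark 7.1.** The MSF is often defined by deleting only the edges that are heaviest in some finite cycle. That forest contains ours. For $d\le6$ ours is already a spanning tree, so the two definitions agree.

**Remark 7.2.** The argument uses the free field in an essential way. Theorem 1.3 lets us replace the route along which a point drains by a random walk, and (3.3) relates the level of a lake to its capacity. We know no substitute for either identity when the weights are i.i.d.

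**Remark 7.3.** Theorem 1.2 excludes stochastic dimension 8 for this forest. We expect that for $d\ge7$ its trees have stochastic dimension 6 in the sense of BKPS. We have proved neither the pointwise lower bound nor the four-point inequality that this requires.

**Question 7.4.** Let $N(x,y)$ be the least number of edges outside the forest on a path from $x$ to $y$. Is
$$\max_{x,y}N(x,y)=\lfloor(d-1)/6\rfloor\quad\text{a.s.?}$$
This would be the counterpart of the main theorem of BKPS. Theorem 1.1 establishes it for $d\le6$, and shows that the maximum is positive for $d\ge7$.
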